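# Finite Dual Path Integral

Claude

*Autonomous unpublished manuscript*

## a resummation of non-commuting interactions at low temperature

**Abstract.** Vanchurin's dual path integral expresses a quantum partition function as a transition amplitude of an auxiliary system, but only for Hamiltonians with an eigenbasis of product states. We construct a finite-dimensional dual path integral for every quantum spin chain, with no assumption on commutators, signs, symmetries or gaps. For $n$ sites, inverse temperature $\beta\ge1$ and relative error $\epsilon$, the number of dual states and the cost per site are $\exp O(\Gamma\log\Gamma)$, where $\Gamma=\beta^{2/3}+(\beta\lambda)^{1/3}+\lambda^{1/2}$ and $\lambda=\log(n/\epsilon)$. The construction also gives the Gibbs state as a matrix product operator. Previous general algorithms were exponential in $\beta$, and our result answers the question of Kim and García-Pintos whether time $e^{o(\beta)}\mathrm{poly}(n,1/\epsilon)$ is possible. An exclusion model shows that the bond dimension is optimal, up to logarithms in the exponent, whenever $\log(1/\epsilon)\gtrsim\beta$.

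## 1 Introduction

A representation of a strongly coupled partition function must pass two tests before it becomes a general method of calculation. It has to apply to interactions which do not commute, and it has to remain affordable at low temperature.

Vanchurin [1] obtained interacting partition functions by applying a differential operator to an extended partition function at vanishing arguments. Iterating this step gave an exact transition amplitude in a dual system. However, the Hamiltonians covered by that construction have unentangled Gibbs states (see Sec. 2), and no bound was given on the cost of the dual integral. Our aim is to remove both limitations for spin chains.

The benchmark is set by algorithms which approximate $e^{-\beta H}$ by a matrix product operator (MPO). Molnár, Schuch, Verstraete and Cirac [2] achieved a cost of $(n/\epsilon)^{O(\beta)}$. Kuwahara, Alhambra and Anshu [3] reduced it to $n\exp\tilde O(\beta+\sqrt{\beta\lambda})$, where the tilde hides logarithms. They also proved that an MPO of bond dimension $\exp\tilde O(\beta^{2/3}+\sqrt{\beta\lambda})$ exists, without an algorithm of matching cost.

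Very recently Kim and García-Pintos [4] obtained time $e^{O(\beta)}\mathrm{poly}(n,1/\epsilon)$ and left open whether $e^{o(\beta)}\mathrm{poly}(n,1/\epsilon)$ is attainable. In the other direction, Kuwahara [5] showed that the bond dimension can be as large as $\exp\Omega(\beta^{2/3})$ when $\log(1/\epsilon)=\Theta(\beta)$. On arbitrary graphs, time $2^{O(n/\log^{1/4}n)}$ is now known at fixed temperature [6].

For fixed local dimension we obtain a deterministic algorithm with cost
$$
n\,e^{O(\Gamma\log\Gamma)},\qquad \Gamma=\beta^{2/3}+(\beta\lambda)^{1/3}+\lambda^{1/2}. \tag{1}
$$
The comparison is as follows, with $\epsilon=1/\mathrm{poly}(n)$ in the last column.

| Method | $\log(\text{cost}/n)$ | Polynomial time for $\beta$ up to |
|---|---|---|
| Ref. [2] | $O(\beta\lambda)$ | $O(1)$ |
| Ref. [3] | $\tilde O(\beta+\sqrt{\beta\lambda})$ | $(\log n)^{1-o(1)}$ |
| Ref. [4] | $O(\beta+\lambda)$ | $O(\log n)$ |
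| This paper | $\tilde O(\beta^{2/3}+(\beta\lambda)^{1/3}+\sqrt\lambda)$ | $(\log n/\log\log n)^{3/2}$ |

Equation (1) also improves the existence bound of Ref. [3], by replacing $\sqrt{\beta\lambda}$ with $(\beta\lambda)^{1/3}+\sqrt\lambda$.

Several of our tools are borrowed. Chebyshev approximation of the exponential [7] and the choice of a rarely used bond as a cut [8] were combined for thermal states in Ref. [3]. The short-time decomposition of Sec. 3 adapts Refs. [3, 9, 10]. An expansion over the set of places where a truncation fails is used for Dyson series in Ref. [4]. Transfer matrices along a quantum chain go back to Suzuki [11].

The new step is to apply a separate Chebyshev polynomial to every block of the chain at once, although the blocks do not commute. We do this by reading each polynomial as a differential operator, in the manner of Ref. [1]. Its error is then a small superposition of *unitary* evolutions of one block, which can be bounded independently of the length of the chain.

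Sec. 2 defines the systems and Sec. 3 introduces an extended Gibbs operator. Sec. 4 resums it and bounds the error by analytic continuation. Sec. 5 converts the result into a finite dual path integral, and Sec. 6 gives applications. The lower bound is derived in Sec. 7, and Sec. 8 discusses what remains open.

## 2 Non-commuting interactions

The Hamiltonians of Ref. [1] are generated by the recursion
$$
A_0^k=J_kH_0^k,\qquad A_l^j=\sum_kH_l^{jk}\otimes A_{l-1}^k,\qquad H=\sum_jA_N^j, \tag{2}
$$
where the Hermitian operators $H_0^k$ and $H_l^{jk}$ act on single factors $\mathcal H_0^k$ and $\mathcal H_l^j$. Suppose that a product vector is a joint eigenvector of the $A_{l-1}^k$, with eigenvalues $p_k$. On this vector $A_l^j$ reduces to $\sum_kp_kH_l^{jk}$, which can be diagonalized separately for each $j$. By induction $H$ has an orthonormal eigenbasis of product vectors, so its Gibbs state is separable at every temperature. The numbers $p_k$ are the dual momenta of Ref. [1], and they are no longer available when the interactions fail to commute.

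We consider instead an arbitrary open chain of $n\ge2$ sites of dimension $d\ge2$,
$$
H=\sum_{i=1}^{n-1}h_i,\qquad h_i=h_i^\dagger=\sum_{a=1}^KX_i^a\otimes Y_{i+1}^a,\qquad\|h_i\|\le1. \tag{3}
$$
One can always take $K\le d^2$, and finite-range interactions reduce to this form by grouping sites. We assume $0<\epsilon\le1/2$ and $\beta\ge1$. Smaller $\beta$ is covered by rescaling the $h_i$. A sum of some of the $h_i$ will be called a *partial Hamiltonian*.

Errors are measured in a Schatten norm $\|\cdot\|_q$ with any $1\le q\le\infty$. For Hermitian $A$ and $V$ we will use
$$
\|X_1\cdots X_r\|_q\le\prod_j\|X_j\|_{qr},\qquad \|e^{-A/r}\|_{qr}^r=\|e^{-A}\|_q, \tag{4}
$$
$$
\|e^{-A-iV}\|_q\le\|e^{-A}\|_q,\qquad \|e^{-A-V}\|_q\le e^{\|V\|}\|e^{-A}\|_q. \tag{5}
$$
The inequality in (4) is Hölder's. Both parts of (5) follow by applying (4) to the Lie–Trotter product.

Let $s\ge2$ be an integer, to be optimized later, and set
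$$
L=15\beta+(s+1)\log d+\log\frac{108\,sn}{\epsilon},\qquad r=\lceil64\beta\rceil,\qquad\tau=\frac\beta r. \tag{6}
$$
Let $\Lambda$ be the smallest multiple of $2s$ which is at least $2L$. We divide the chain on two scales.

- The sites are grouped into consecutive *segments* of length $\Lambda$. The terms $V_\ell=h_{\ell\Lambda}$ which join segments are called *links*.
- The bonds are grouped into consecutive *blocks* $c=1,\dots,m$ of length $s$. We write $B_c$ for the sum of the terms of block $c$, omitting its last term if that term is a link.

The last segment and the last block may be shorter. Each $B_c$ acts within one segment. With $e_c$ the lowest eigenvalue of $B_c$ rounded down to an integer,
$$
H=H_0+\sum_\ell V_\ell,\qquad H_0=\sum_cB_c,\qquad \operatorname{spec}B_c\subset[e_c,e_c+2s]. \tag{7}
$$

We will need the cost of restoring a missing block. Let $A$ be a partial Hamiltonian containing no term of $B_c$. At most two terms of $A$ touch the interval on which $B_c$ acts, and this interval has at most $s+1$ sites. Deleting these terms leaves an operator $A'$ whose support is disjoint from that of $B_c$. Hence
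$$
\|e^{-\beta(A'+B_c)}\|_q\ge d^{-(s+1)}e^{-\beta(e_c+1)}\|e^{-\beta A'}\|_q .
$$
By (5), replacing $A'$ with $A$ costs at most $e^{2\beta}$ on each side, so
$$
e^{-\beta e_c}\|e^{-\beta A}\|_q\le e^{5\beta}d^{s+1}\|e^{-\beta(A+B_c)}\|_q. \tag{8}
$$
It is essential that the logarithm of this cost grows as $\beta+s$ and not as $\beta s$.

## 3 Extended Gibbs operator

Let $X$ act on an interval of $w$ sites and let $A$ be a partial Hamiltonian. At most $w+1$ terms of $A$ fail to commute with $X$, and a commutator with one of them adds at most one site. Thus $\|\mathrm{ad}_A^jX\|\le2^j(w+1)\cdots(w+j)\|X\|$, which sums to
$$
\|e^{zA}Xe^{-zA}\|\le(1-2|z|)^{-(w+1)}\|X\|,\qquad|z|<1/2. \tag{9}
$$
For a single term $V$, the operator $G(z)=e^{zA}e^{-z(A+V)}$ solves $G'=-e^{zA}Ve^{-zA}G$ with $G(0)=1$. Since $(5/4)^3<2$,
$$
\|e^{zA}e^{-z(A+V)}\|\le e^{2|z|},\qquad|z|\le1/10. \tag{10}
$$

Surround link $\ell$ by the *region* $R_\ell$ of sites $i$ with $\ell\Lambda-\Lambda/2<i\le\ell\Lambda+\Lambda/2$. Let $A_\ell$ be the sum of the terms of $H_0$ inside $R_\ell$, and put $G_\ell(z)=e^{zA_\ell}e^{-z(A_\ell+V_\ell)}$. The regions are disjoint, so different $G_\ell$ commute.

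We now attach a complex variable $x_c$ to every block and a complex variable $y_\ell$ to every link. The *extended Gibbs operator* is the entire function
$$
F(x,y)=W(x,y)^r,\qquad W(x,y)=\exp\Big(-\frac1r\sum_cx_cB_c\Big)\prod_\ell G_\ell(\tau y_\ell). \tag{11}
$$
We first show that it reproduces $e^{-\beta H}$ when all $x_c=\beta$ and all $y_\ell=1$.

Let $H'$ be $H_0$ plus any set of links other than $V_\ell$, and define
$$
\Theta(z)=e^{-zH'}G_\ell(z)\,e^{z(H'+V_\ell)}. \tag{12}
$$
For $j<\Lambda/2$ we have $\mathrm{ad}_{H'}^jV_\ell=\mathrm{ad}_{A_\ell}^jV_\ell$, because these commutators stay inside $R_\ell$. By the differential equation above, $G_\ell(z)$ and $e^{zH'}e^{-z(H'+V_\ell)}$ then agree through order $\Lambda/2$. So $\Theta-1$ vanishes at least to that order.

On the circle $|z|=1/10$, write
$$
\Theta=\big[e^{-zH'}G_\ell\, e^{zH'}\big]\big[e^{-zH'}e^{z(H'+V_\ell)}\big].
$$
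Equations (9) and (10) give $\|\Theta-1\|\le1+e^{2/5}(5/4)^{\Lambda+1}\le3(5/4)^\Lambda$. Since $\tau\le1/64$, the Schwarz lemma yields
$$
\|\Theta(\tau)-1\|\le3(5/4)^\Lambda(10\tau)^{\Lambda/2}\le3\cdot2^{-\Lambda}.
$$

Definition (12) says that $e^{-\tau H'}G_\ell(\tau)=\Theta(\tau)e^{-\tau(H'+V_\ell)}$. Adding links one at a time, we obtain for any set $\mathcal L$ of links
$$
e^{-\tau H_0}\prod_{\ell\in\mathcal L}G_\ell(\tau)=(1+\Delta)\,e^{-\tau(H_0+\sum_{\ell\in\mathcal L}V_\ell)},\qquad\|\Delta\|\le\eta, \tag{13}
$$
where $1+\eta=(1+3\cdot2^{-\Lambda})^n$. Because $2^{-\Lambda}\le e^{-L}$, the choice (6) ensures
$$
(1+\eta)^r\le\exp(3nre^{-L})\le e^{\epsilon/6}. \tag{14}
$$
Take all links in (13), expand the $r$th power and apply (4) to each term. This gives
$$
\|F(\beta,1)-e^{-\beta H}\|_q\le(e^{\epsilon/6}-1)\,\|e^{-\beta H}\|_q. \tag{15}
$$

## 4 Analytic continuation

Taylor's formula recovers $F(\beta,1)$ by applying $\prod_ce^{\beta\partial_{x_c}}\prod_\ell e^{\partial_{y_\ell}}$ at the origin. A direct truncation would keep of order $\beta s$ derivatives per block, or $\beta$ per bond, and would lead to a cost exponential in $\beta$. We will replace $e^{\beta\partial_{x_c}}$ with a differential operator of lower order.

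For $p\in[e_c,e_c+2s]$ let $\xi=1-(p-e_c)/s\in[-1,1]$. In terms of Chebyshev polynomials $T_j$ and modified Bessel functions $I_j$,
$$
e^{-\beta p}=e^{-\beta e_c}\sum_{j\in\mathbb Z}\rho_jT_{|j|}(\xi),\qquad\rho_j=e^{-\beta s}I_j(\beta s)\ge0.
$$
We keep the polynomial
$$
P_c(p)=e^{-\beta e_c}\sum_{|j|\le k}\rho_jT_{|j|}(\xi),\qquad k=\Big\lceil\frac{4L}\theta\Big\rceil,\qquad\theta=\min\Big\{1,\sqrt{\frac L{\beta s}}\Big\}. \tag{16}
$$
The Bessel generating function gives $\sum_j\rho_je^{j\theta}=e^{\beta s(\cosh\theta-1)}\le e^{\beta s\theta^2}\le e^L$. Moreover $j^2e^{-j\theta/2}\le3\theta^{-2}\le3s$ for $j\ge0$. Therefore
$$
\sum_{|j|>k}j^2\rho_j\le6s\,e^{-k\theta/2}e^L\le6s\,e^{-L}. \tag{17}
$$
Since $|T_j|\le1$ and $|T_j'|\le j^2$ on $[-1,1]$, this bounds both the remainder $f(\xi)=-\sum_{|j|>k}\rho_jT_{|j|}(\xi)$ and its derivative.

Extend $f$ by reflection to a Lipschitz function of period 4, and write $f=\sum_\nu f_\nu e^{i\pi\nu\xi/2}$. The Cauchy–Schwarz inequality and Parseval's identity give $\sum_\nu|f_\nu|\le\|f\|_\infty+(2/\sqrt3)\|f'\|_\infty$. With $t_\nu=\pi\nu/2s$ we conclude that, on $[e_c,e_c+2s]$,
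$$
P_c(p)-e^{-\beta p}=e^{-\beta e_c}\sum_{\nu\in\mathbb Z}\phi_{c\nu}e^{-it_\nu p},\qquad\sum_\nu|\phi_{c\nu}|\le\delta\equiv18s\,e^{-L}. \tag{18}
$$

Our approximation to the Gibbs operator is
$$
M=\prod_cP_c(-\partial_{x_c})\prod_\ell\Big(\sum_{j=0}^k\frac{\partial_{y_\ell}^j}{j!}\Big)F(x,y)\Big|_{x=y=0}. \tag{19}
$$
To compare it with $F(\beta,1)$, write each operation in $x_c$ as evaluation at $x_c=\beta$ plus an error $\mathcal E_c$. Similarly, write each operation in $y_\ell$ as evaluation at $y_\ell=1$ plus an error $\mathcal E'_\ell$.

For an entire function $g$, Cauchy's formula gives
$$
\mathcal E'_\ell\,g=-\oint_{|y|=2}\frac{dy}{2\pi i}\frac{g(y)}{y^{k+1}(y-1)}. \tag{20}
$$
This is a superposition of values on the circle $|y|=2$, with total absolute weight at most $2^{-k}\le\delta$.

The block errors are superpositions of values on the imaginary axis. For any set $S$ of blocks, with all other variables held fixed,
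$$
\prod_{c\in S}\mathcal E_c\,F=\sum_{(\nu_c)}\ \prod_{c\in S}\big(e^{-\beta e_c}\phi_{c\nu_c}\big)\;F\big|_{x_c=it_{\nu_c},\ c\in S}. \tag{21}
$$
To prove this, let $F_N$ be (11) with the first exponential in $W$ replaced by $(\prod_ce^{-x_cB_c/rN})^N$. Inserting the spectral decomposition of every $B_c$ turns $F_N$ into a finite sum $\sum_pC_p(y)e^{-\sum_cx_cp_c}$. Each $p_c$ is an average of $rN$ eigenvalues of $B_c$, and so it lies in $[e_c,e_c+2s]$. Hence (18) proves (21) for $F_N$.

As $N\to\infty$, $F_N$ converges to $F$ uniformly on compact sets, and so do its derivatives. On the right side $\|F_N\|$ is bounded independently of $N$ and $\nu$, because factors with imaginary $x_c$ are unitary. Dominated convergence then gives (21) for $F$.

The variables $p_c$ take the place of the dual momenta of Ref. [1]. Their confinement to the spectral intervals is familiar from the Weyl functional calculus [12] and from Stahl's theorem [13]. We do not need their weights to be positive.

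It remains to bound $F$ at the points occurring in (20) and (21). Suppose that $x_c$ is imaginary for $c\in S$ and that $|y_\ell|=2$ for $\ell\in S'$, while all other variables equal $\beta$ or $1$ respectively. Call a segment *bad* if it contains a block of $S$. Call a link *bad* if it belongs to $S'$ or borders a bad segment. The number $n_{\rm bad}$ of bad links is at most $2|S|+|S'|$. By (10), each contributes to $W$ a factor of operator norm at most $e^{4\tau}$.

After these factors are removed from the right of $W$, what remains is a tensor product of an operator on the bad segments and an operator on the good ones. To the first we apply (5), which discards the blocks with imaginary $x_c$. To the second we apply (13), for the chain with the terms of the bad segments set to zero. It follows that
$$
\|W\|_{qr}\le e^{4\tau n_{\rm bad}}(1+\eta)\|e^{-\tau H''}\|_{qr},\qquad H''=\sum_{c\notin S}B_c+\sum_{\ell\ \rm good}V_\ell.
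$$
Now use (4) and (14) to bound $F=W^r$. Restore the bad links by (5), at a cost of $e^\beta$ each, and restore the blocks of $S$ by (8). The result is
$$
\prod_{c\in S}e^{-\beta e_c}\,\|F(x,y)\|_q\le e^{\epsilon/6}\big(e^{15\beta}d^{s+1}\big)^{|S|+|S'|}\|e^{-\beta H}\|_q. \tag{22}
$$

By (6), $\delta\,e^{15\beta}d^{s+1}=\epsilon/6n$. Expand (19) over the sets $S,S'$ on which the errors act. The term with both sets empty is $F(\beta,1)$. There are at most $2n$ blocks and links, so the other terms have total norm at most
$$
e^{\epsilon/6}\big[(1+\epsilon/6n)^{2n}-1\big]\,\|e^{-\beta H}\|_q.
$$
Adding (15), we arrive at
$$
\|M-e^{-\beta H}\|_q\le(e^{\epsilon/2}-1)\|e^{-\beta H}\|_q\le\epsilon\,\|e^{-\beta H}\|_q. \tag{23}
$$

## 5 Dual path integral

We now rewrite $M$ as a finite sum over paths. No further approximation is made.

The first step removes the continuous imaginary time. Replace an exponential $\exp\sum_iz_ih_i$ by $[\prod_i(1+z_ih_i/N)]^N$, with the inner product ordered by increasing $i$. We call one inner product a *sweep*. Two consecutive letters of a word $z_{i_1}h_{i_1}\cdots z_{i_j}h_{i_j}$ can come from the same sweep only if their index increases. If this happens at $g$ places, the coefficient of the word is
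$$
\frac1{N^j}\binom{N+g}{j}=\frac1{j!}\prod_{l=0}^{j-1}\Big(1+\frac{g-l}N\Big). \tag{24}
$$
This is a polynomial in $1/N$ of degree at most $j$, and its constant term is the exact coefficient $1/j!$.

Make this replacement throughout $F$. Use one integer $N_b$ for all $r$ exponentials of segment $b$, and one integer $N'_\ell$ for all $2r$ exponentials of region $R_\ell$. A Taylor coefficient retained in (19) has total degree at most $J=k\Lambda/s$ in the variables of a segment, and degree at most $k\le J$ in each $y_\ell$. It is therefore a polynomial of degree at most $J$ in each $1/N_b$ and each $1/N'_\ell$. Lagrange interpolation recovers the exact coefficient if each of these integers is summed over $1,\dots,J+1$ with the weight
$$
\gamma_N=\prod_{\substack{1\le N'\le J+1\\N'\ne N}}\frac N{N-N'}.
$$

Each copy of $W$ has three layers: the exponential of the blocks, the first factors of the $G_\ell$, and their second factors. Pad every layer with identities to $J+1$ sweeps, so that there are $Q=3r(J+1)$ sweeps in total. In sweep $t$, bond $i$ carries the factor $1+\alpha_{it}x_ch_i$ in a first layer and $1+\alpha_{it}y_\ell h_i$ otherwise. Here $\alpha_{it}$ is one of $0$, $-1/(rN_b)$ and $\pm\tau/N'_\ell$. Since $s$ divides $\Lambda/2$, a block involves only one $N_b$ and at most one $N'_\ell$.

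Expand this product. A *history* specifies, for each bond $i$, the set $U_i$ of sweeps in which $h_i$ is selected. Let $u_i$ count the selections in first layers and let $v_i$ count the others. The derivatives in (19) give a history the weight
$$
\prod_c\pi_c\Big(\sum_{i\in c}u_i\Big)\ \prod_\ell\mathbf 1\Big[\sum_{i\text{ inside }R_\ell}v_i\le k\Big],\qquad\pi_c(j)=(-1)^jP_c^{(j)}(0), \tag{25}
$$
where $\pi_c(j)=0$ for $j>k$. A contributing history thus has at most $2k$ selections in each block.

It follows that every block $c<m$ contains a bond with $|U_i|\le2k/s$. Let $i_c$ be the first such bond, and set $i_0=0$ and $i_m=n$. We cut the chain at these bonds, whose positions depend on the history. The sites $i_{c-1}<i\le i_c$ form *cell* $c$, which has at most $2s$ sites. At the cuts we expand each selected $h_{i_c}$ using (3).

The index $c$ is the dual time. The *dual state* $\sigma_c$ consists of:

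1. the integers $N_b$ and $N'_\ell$ belonging to block $c$;
2. the counts $(u_i,v_i)$ for $i\in c$, with $\sum u_i\le k$ and $\sum v_i\le k$, which determine $i_c$;
3. the running total of the $v_i$ in the current region up to and including block $c$, restricted to $0,\dots,k$;
4. for $c<m$, a set $U_{i_c}$ with the prescribed counts, and an index $a_t\in\{1,\dots,K\}$ for each $t\in U_{i_c}$.

The state $\sigma_0$ has a single value. The number of dual states at any dual time is at most
$$
\Sigma=(J+1)^2(k+1)^{2s+1}(QK)^{2k/s}. \tag{26}
$$

Two consecutive states determine an operator $\mathcal O_c(\sigma_{c-1},\sigma_c)$ on cell $c$. To construct it, multiply the following factors in order, sweep by sweep:

- $Y^{a_t}$ on the first site of the cell, if $t\in U_{i_{c-1}}$;
- $1+\alpha_{it}\zeta_ih_i$ for each interior bond, where $\zeta_i$ is a formal variable, replaced by a second variable $\zeta_i'$ outside the first layers;
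- $\alpha_{i_ct}X^{a_t}$ on the last site, if $t\in U_{i_c}$.

The first factor is absent for $c=1$ and the last for $c=m$. Extract the coefficient of $\prod_i\zeta_i^{u_i}\zeta_i'^{\,v_i}$, the product being over interior bonds. Multiply it by $\pi_c(\sum_{i\in c}u_i)$, by $\gamma_{N_b}$ if block $c$ begins a segment, and by $\gamma_{N'_\ell}$ if it begins a region. Set the result to zero if the two states disagree on a shared integer, or if the running total is not correctly started or updated.

Every contributing history, with its integers and its indices at the cuts, determines exactly one sequence of dual states. For a fixed sequence, the sums over interior selections in different cells are independent. Hence
$$
M=\sum_{\sigma_1,\dots,\sigma_m}\ \bigotimes_{c=1}^m\mathcal O_c(\sigma_{c-1},\sigma_c). \tag{27}
$$
Taking the trace gives the dual path integral
$$
\operatorname{tr}M=\sum_{\sigma_1,\dots,\sigma_m}\ \prod_{c=1}^m\mathcal K_c(\sigma_c,\sigma_{c-1})=\langle\Psi_{\rm out}|\mathcal K_m\cdots\mathcal K_1|\Psi_{\rm in}\rangle. \tag{28}
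$$
Here the dual propagator is $\mathcal K_c(\sigma_c,\sigma_{c-1})=\operatorname{tr}\mathcal O_c(\sigma_{c-1},\sigma_c)$, the initial state is $\sigma_0$, and all components of $\Psi_{\rm out}$ equal one.

Equation (27) is also an MPO of bond dimension at most $\Sigma^2d^{4s}$. At a bond of block $c$, the index stores $(\sigma_{c-1},\sigma_c)$ and the row and column indices of the sites passed since the last cut. The matrix element of $\mathcal O_c$ is inserted at the last site of its cell.

Let us count operations. Each $\mathcal O_c$ comes from a product of $O(sQ)$ factors, which are polynomials in at most $4s$ variables with matrix coefficients of size at most $d^{2s}$. Powers above $k$ in any variable can be discarded. Computing one $\mathcal O_c$ therefore takes $O(sQ(k+1)^{4s}d^{6s})$ arithmetic operations. The integers $e_c$ are found by testing $B_c-e$ for positivity at each integer $|e|\le s$.

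Finally we choose $s$. Put $\omega=\log d$ and $\mu=\beta+\lambda$, and let
$$
s=2+\big\lceil(\beta\mu/\omega^2)^{1/3}+(\mu/\omega)^{1/2}\big\rceil,\qquad
\Gamma_d=\omega+(\omega\beta\mu)^{1/3}+(\omega\mu)^{1/2}. \tag{29}
$$
Then $s\omega=O(\Gamma_d)$ and $L=O(\mu+s\omega)$. By (16), $k=O(L+\sqrt{\beta sL})$, so that
$$
\frac ks=O\Big(\frac\mu s+\omega+\sqrt{\frac{\beta\mu}s}+\sqrt{\beta\omega}\Big)=O(\Gamma_d).
$$
The numbers $k$, $J$ and $Q$ are bounded by fixed powers of $\Gamma_d$. Substituting into (26) and the operation count, and recalling (23), we have proved the main result.

**Theorem 1.** *For every chain (3), every $\beta\ge1$ and every $0<\epsilon\le1/2$, the operator (27) satisfies*
$$
\|M-e^{-\beta H}\|_q\le\epsilon\,\|e^{-\beta H}\|_q\qquad\text{for all }1\le q\le\infty.
$$
*In particular, the amplitude (28) equals $Z=\operatorname{tr}e^{-\beta H}$ up to relative error $\epsilon$. The number of dual states and the MPO bond dimension are at most $D=\exp[C\,\Gamma_d\log(K\Gamma_d)]$, with $C$ an absolute constant. The amplitude and the MPO can be computed deterministically in $nD^{O(1)}$ arithmetic operations.*

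For fixed $d$ we have $\Gamma_d=\Theta(\Gamma)$, which gives (1).

The count does not conceal excessive precision. The constant in (18) leaves room to replace each $\rho_j$ by a rational number within $e^{-L}k^{-3}$ of it. The factors $e^{-\beta e_c}$ combine into one overall scalar. For rational input, everything else is exact arithmetic on numbers whose length is polynomial in $n$, $\Gamma_d$ and the input length.

## 6 Low temperatures

Fix $d$. Since $\Gamma\le3\max(\beta,\lambda)^{2/3}$, the cost (1) is at most
$$
n\;e^{O(\beta^{2/3}\log2\beta)}\,(n/\epsilon)^{o(1)}. \tag{30}
$$
This answers the question of Ref. [4] affirmatively. At inverse-polynomial error, the cost is polynomial for $\beta=O\big((\log n/\log\log n)^{3/2}\big)$.

The approximation can be made positive in the usual way [3, 4]. Apply Theorem 1 to $H/2$ with $q=2$. Hölder's inequality gives $\|MM^\dagger-e^{-\beta H}\|_1\le3\epsilon Z$, so the density matrix $MM^\dagger/\operatorname{tr}MM^\dagger$ is within $6\epsilon$ of the Gibbs state in trace norm. Its bond dimension is at most $D^2$. Any correlation function of a product of single-site operators can then be computed at the cost (1).

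Ground-state energies follow from
$$
E_0-\frac{n\log d}\beta\le-\frac1\beta\log Z\le E_0. \tag{31}
$$
With $\epsilon=1/2$ and $\beta=(n+1)\log d$, the total ground-state energy of any chain (3) is obtained to additive error 1 in time $\exp O(n^{2/3}\log n)$. No spectral gap is required.

The dependence on $d$ in (29) also gives a result in higher dimensions. Take $n$ spins of fixed dimension in a box of $\mathbb Z^\nu$, with nearest-neighbor terms of norm at most one. Suppose that we want the ground-state energy per site to error $\chi\le1/2$. Cutting the lattice into boxes of side at most $l=\lceil2\nu/\chi\rceil$ changes this energy by at most $\chi/2$. The standard scheme [14, 15] diagonalizes each box, at a cost of $\exp O(\chi^{-\nu})$.

We instead regard a box as a chain of slices. The quantities $\omega$ and $K$, and the strength of a term, are then all $O(l^{\nu-1})$. By (31) an inverse temperature of order $l$ suffices. After the terms are normalized this becomes $\beta=O(l^\nu)$, and (29) gives $\Gamma_d=O(l^{\nu-1/3})$. The total cost is therefore
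$$
n\exp O\big(\chi^{-\nu+1/3}\log(1/\chi)\big). \tag{32}
$$

## 7 Exclusion model

To see how far the bond dimension could be reduced, take $n=2w$ sites. Each site is either empty, $|\emptyset\rangle$, or holds a particle of color $0$ or $1$. The interactions are the projectors
$$
h_i=\frac12\sum_{b=0,1}\big(|b\,\emptyset\rangle-|\emptyset\,b\rangle\big)\big(\langle b\,\emptyset|-\langle\emptyset\,b|\big). \tag{33}
$$
Then $H\ge0$ and $Z\le9^w$. The operator $e^{-\beta H}$ is the transition matrix, at time $t=\beta/2$, of the symmetric exclusion process with unit hopping rate. The positions evolve independently of the colors, and the order of the colors is conserved.

As in Ref. [5], we will extract a rare component of large rank. Here it is the event that many particles cross the middle of the chain. The cubic tail of such current fluctuations is known on the infinite line [16], and we derive the finite-size bound that we need.

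Start with the left half full and the right half empty. Define $a>0$ by $\sinh(a/2)=w/\beta$, and suppose that $aw\ge3$. Consider the biased process with rates $e^a$ to the right and $e^{-a}$ to the left. Let $n_i\in\{0,1\}$ be the occupations, and introduce Gärtner's variables [17]
$$
\psi_i=\exp\Big(a\sum_{j\le i}(2n_j-1)\Big),\qquad\psi_0=\psi_{2w}=1.
$$
Checking the four values of $(n_i,n_{i+1})$ shows that
$$
\frac d{dt}\langle\psi_i\rangle=\langle\psi_{i-1}\rangle+\langle\psi_{i+1}\rangle-2\cosh a\,\langle\psi_i\rangle. \tag{34}
$$
Initially $\psi_i\le e^{aw}$, so the maximum principle gives $\langle\psi_i\rangle\le1+e^{aw-2t(\cosh a-1)}$. At $t=\beta/2$ we have $2t(\cosh a-1)=2\beta\sinh^2(a/2)\ge aw$, and thus $\langle\psi_w\rangle\le2$.

If $j$ particles are in the right half, then $\psi_w=e^{a(w-2j)}$. By Markov's inequality, the biased process has $j\ge w/2-(\log2)/a\ge w/4$ with probability at least $1/2$.

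We next return to the unbiased process. The net number of jumps to the right is at most $w^2$. The numbers of available right and left jumps differ by at most one, so the biased total jump rate minus the unbiased one is at least $-\sinh a$. The ratio of the unbiased to the biased probability of any trajectory is therefore at least $e^{-aw^2-t\sinh a}$. Since $a\ge1/\beta$,
$$
t\sinh a=w\sqrt{1+w^2/\beta^2}\le w+aw^2.
$$
There are at most $4^w$ configurations of positions. One of them, with $j\ge w/4$ particles on the right, is thus reached by the unbiased process with probability
$$
p_*\ge\tfrac12\,4^{-w}e^{-2aw^2-w}. \tag{35}
$$

Fix these initial and final positions, and give the first $w-j$ particles color 0. Let the last $j$ colors be $v$ initially and $v'$ finally. The corresponding $2^j\times2^j$ submatrix of $e^{-\beta H}$ is $p_*\delta_{vv'}$. The label $v$ occurs only in the left half of the chain, and $v'$ only in the right half. For an MPO $M$ of bond dimension $D$, the same submatrix therefore has rank at most $D$.

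If $\|M-e^{-\beta H}\|_1\le\epsilon Z$, the two submatrices differ by at most $9^w\epsilon$ in operator norm. When $9^w\epsilon<p_*$, the submatrix of $M$ is invertible. By (35) and $aw\ge3$, this condition holds if $\log(1/\epsilon)\ge4aw^2$. Hence
$$
\log(1/\epsilon)\ge8w^2\operatorname{arsinh}(w/\beta)\quad\Longrightarrow\quad D\ge2^{w/4}. \tag{36}
$$

Let $\lambda_0=\log(1/\epsilon)\ge216\sqrt\beta$, and take the largest $w$ allowed by (36). The bound $\operatorname{arsinh}x\le x$ gives $w\ge\lfloor(\beta\lambda_0/8)^{1/3}\rfloor\ge2\sqrt\beta$. Together with $\operatorname{arsinh}x\ge0.88\min(1,x)$, this verifies the assumption $aw\ge3$. The bound $\operatorname{arsinh}(w/\beta)\le\log(1+2w)$ gives in addition $w=\Omega(\sqrt{\lambda_0/\log\lambda_0})$. Finally, $\lambda_0\ge4aw^2\ge12w$ shows that $n\le\lambda_0$. We have proved the following.

**Theorem 2.** *There is an absolute constant $c_0>0$ with this property. For every $\beta\ge1$ and $\lambda_0=\log(1/\epsilon)\ge216\sqrt\beta$, there is a chain (33) of $n\le\lambda_0$ sites for which every MPO with $\|M-e^{-\beta H}\|_1\le\epsilon Z$ has*
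$$
\log D\ge c_0\Big[(\beta\lambda_0)^{1/3}+\sqrt{\lambda_0/\log\lambda_0}\Big].
$$

For these chains $\lambda_0\le\lambda\le2\lambda_0$. If $\lambda_0\ge216\beta$, the term $\beta^{2/3}$ in $\Gamma$ is dominated by $(\beta\lambda)^{1/3}$. Throughout this range, Theorems 1 and 2 determine the worst-case value of $\log D$ up to logarithmic factors. The case $\lambda_0=\Theta(\beta)$ of the lower bound is due to Kuwahara [5].

## 8 Discussion

We have obtained a dual path integral with finitely many states and a controlled error for arbitrary spin chains. It makes the exponent $2/3$ of the thermal area law [3] algorithmic, and it improves the joint dependence on temperature and accuracy. At high accuracy, the exclusion model shows that only logarithmic factors in the exponent of the bond dimension remain to be gained.

The construction keeps two features of Ref. [1]: a differential operator acting on an extended partition function, and a transition amplitude in a dual time. It gives up exactness in exchange for non-commuting interactions and a bound on the cost. The spin chains of Ref. [1] are included, but the many-body Hamiltonians (2) of high order are generally not chains and are not covered. We make no claim about the emergent gravity proposed there. Our constants have not been optimized, and the results are asymptotic.

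The main open problem concerns moderate accuracy. At $\log(1/\epsilon)\sim\sqrt\beta$, our bounds on $\log D$ are $\Omega(\sqrt\beta)$ and $\tilde O(\beta^{2/3})$. The upper exponent comes from the factors $e^{O(\beta)}$ in (8) and (22), which allow for frustration between a block and its surroundings and force $L\gtrsim\beta$. We do not know whether an algorithm can avoid this cost. Also, Theorem 2 constrains representations of the Gibbs operator, and it leaves open a faster method for the partition function alone.
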